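\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Cp}{\overline{\mathbb C}_+}
\newcommand{\Bb}{\mathbf B}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Zz}{\mathcal Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\esssup}{\operatorname*{ess\,sup}}

\begin{document}

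\title[Wave operators for the linearized Euler equations]
{The $L^p$-boundedness of wave operators for the Euler equations
linearized at shear flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 76E05, Secondary 47A40, 35Q31}
\keywords{$L^p$-spaces, wave operators, Rayleigh equation, shear flows}

\begin{abstract}
We prove that the two dimensional Euler equations linearized at a smooth
shear flow $(b(y),0)$ in a periodic channel or on a torus, with critical
points of arbitrary finite orders, generate a bounded group on vorticities in
$L^p$, $1<p<\infty$, if and only if Rayleigh's equation has no unstable or
neutral modes. The wave operators are then isomorphisms of $L^p$, which reduces
the linearized flow to pure transport. In $L^1$ and $L^\infty$ the norm of the
group is then of exact order $\log^2t$ if $b$ has a critical point, and of
exact order $\log t$ if $b$ has none and is not linear.
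\end{abstract}

\maketitle

\section{Introduction, Theorems}

We consider the vorticity equation of an ideal fluid linearized at a shear
flow $(b(y),0)$:
\[
\pa_t\omega+L\omega=0,\quad L=L_0+B,\quad L_0=b(y)\pa_x,\quad
B=b''(y)\pa_x(-\Delta)^{-1}
\]
on $M=\T\times I$, $\T=\R/2\pi\Z$. Here $I$ is either $[0,\ell]$, with the
Dirichlet condition for $\Delta$ on the walls, or $\R/\ell\Z$, and $B$
annihilates functions of $y$ alone. The profile $b\in C^\infty(I)$ is real and
of \emph{finite type}: at each point of $I$ some derivative of positive order
is non-zero. Every non-constant analytic profile is of finite type. There are
then finitely many critical points $y_j$, possibly on the walls, and
\[
b(y)-b(y_j)=\beta_j(y-y_j)^{m_j}(1+O(y-y_j)),\quad \beta_j\ne0,\quad m_j\ge2.
\]
The following facts are elementary:
\begin{itemize}
\item $e^{-tL_0}f(x,y)=f(x-tb(y),y)$ is isometric and $B$ is bounded in
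$L^p(M)$, $1\le p\le\infty$, so the Dyson series defines $e^{-tL}$ in these
spaces. Both groups commute with complex conjugation, and the reflection
$x\to-x$ reverses time.
\item On functions $e^{ikx}f(y)$, $k=1,2,\dots$, $L$ acts as $ikR_k$, where
\[
R_k=b+b''G_k,\qquad G_k=(k^2-\pa_y^2)^{-1}.
\]
\end{itemize}

The flow is linearly stable in $L^p$ if $e^{-tL}$ is bounded there uniformly in
$t$. We study this property together with the wave operators
\begin{equation}\label{W}
W_\pm=\lim_{t\to\pm\infty}e^{tL}e^{-tL_0}.
\end{equation}
If they exist strongly and are isomorphisms of $L^p(M)$, then
\begin{equation}\label{inter}
e^{-tL}=W_\pm e^{-tL_0}W_\pm^{-1},
\end{equation}
and the linearized flow inherits the $L^p$-properties of transport.

For $p=2$, stability follows from Arnold's criteria \cite{Ar} when they apply.
They rest on a quadratic conservation law, which has no counterpart for
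$p\ne2$. Stability in the maximum norm of vorticity is a question of Yudovich
\cite{Yu} (see also \cite{El}), and Elgindi and Huang \cite{EH} point out that
even quantitative stability beyond $L^2$ is unknown in general. The linear
theory, too, has been developed for data in $L^2$-based spaces. For monotone
$b$, Faddeev \cite{Fa} and Stepin \cite{St} treated $R_k$ as a Friedrichs
model; inviscid damping and scattering in Sobolev spaces were proved in
\cite{Zi,WZZ1,Ji}; $L^2$-bounded wave operators are constructed, e.g., in
\cite{LZ}. For non-degenerate critical points, Wei, Zhang and Zhao \cite{WZZ2}
proved the limiting absorption principle and the vorticity depletion predicted
in \cite{BM}, and in \cite{WZZ3} they constructed a wave operator for the
Kolmogorov flow. Pointwise decay for smooth data was obtained in
\cite{IIJ,BG1} and, with optimal rates, in \cite{BCJ}; singular points of
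Rayleigh's equation are analyzed in \cite{BG2}. Growth caused by embedded
eigenvalues is exhibited in \cite{LRWZ}. We know of no earlier bound for
$e^{-tL}$ in $\Bb(L^p)$, $p\ne2$, which is uniform in time, apart from the
trivial case $b''=0$.

The answer depends on the solutions of Rayleigh's equation. Throughout, $c$
lies in $\Cp=\{\im c\ge0\}$ and, for real $c$, $(b-c)^{-1}$ stands for
$(b-c-i0)^{-1}$. We write $\mathring I$ for the interior of $I$ and set
$\Zz_c=\{y_j\colon b(y_j)=c\}$. If $I$ is a circle, $H^1_0(I)$ means $H^1(I)$.

\begin{definition}\label{reg}
A \emph{mode} is a function $\psi\in H^1_0(I)\setminus\{0\}$ which satisfies
\begin{equation}\label{Ray}
-\psi''+k^2\psi+\frac{b''}{b-c}\psi=0
\end{equation}
in $\mathring I\setminus\Zz_c$ in the sense of distributions, for some integer
$k\ge1$ and some $c\in\Cp$. We call $b$ \emph{regular} if it has no mode, and
\emph{singular} if it has one.
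\end{definition}

Regularity is the usual assumption that the $R_k$ have no eigenvalues and no
generalized embedded eigenvalues (cf.\ \cite{WZZ2,BCJ}). The Poiseuille flow,
the flows $(y-\ell/2)^{2n}$ in the channel, and the Kolmogorov flow
$\sin(2\pi y/\ell)$ on the torus with $\ell>2\pi$ are regular; see
\S\ref{ex}.

\begin{theorem}\label{T1}
Let $b$ be regular and $1<p<\infty$. Then
\[
\sup_{t\in\R}\|e^{-tL}\|_{\Bb(L^p)}<\infty .
\]
The limits \eqref{W} exist strongly in $L^p(M)$, they are isomorphisms of
$L^p(M)$, and \eqref{inter} holds.
\end{theorem}

Theorem \ref{T1} places no restriction on the number or the orders of the
critical points, or on coincidences between their levels. Its hypothesis is
also necessary.

\begin{theorem}\label{T2}
Let $b$ be singular and $1<p<\infty$. Then, for every $\alpha<1/p$,
\[
\limsup_{t\to\infty}t^{-\alpha}\|e^{-tL}\|_{\Bb(L^p)}=\infty .
\]
\end{theorem}

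At the end points regular flows grow slowly, at a rate which detects the
critical points.

\begin{theorem}\label{T3}
Let $b$ be regular and $b''\not\equiv0$. Let $\nu=2$ if $b$ has a critical
point and $\nu=1$ otherwise. Then, for $p=1$ and $p=\infty$,
\[
C^{-1}(\log|t|)^\nu\le\|e^{-tL}\|_{\Bb(L^p)}\le C(\log|t|)^\nu,\quad |t|\ge2.
\]
\end{theorem}

One logarithm comes from the resonance between heights of equal speed. The
other appears at a distance $r$ from a critical point, where the wave numbers
$k\ll1/r$ add up to a Hilbert transform in $x$.

\begin{corollary}\label{Cor}
Let $b$ be regular, $1<p<\infty$ and $\omega(t)=e^{-tL}\omega_0$ with
$\omega_0\in L^p(M)$. Then
$C^{-1}\|\omega_0\|_p\le\|\omega(t)\|_p\le C\|\omega_0\|_p$, and
$\omega(t,x+tb(y),y)\to W_\pm^{-1}\omega_0$ in $L^p(M)$ as $t\to\pm\infty$.
If $\int\omega_0\,dx=0$, the velocity $\nabla^\perp\Delta^{-1}\omega(t)$ tends
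to zero in $L^p(M)$, and uniformly when $p>2$.
\end{corollary}

These results concern the linearized equation; the nonlinear form of
Yudovich's question is not settled here.

The remaining sections contain the proofs. We write $\Bb(X)$ for the bounded
operators on $X$ and $\la f,g\ra=\int f\bar g$. The constants implicit in
$\ls$, $\gtrsim$ and $\asymp$ depend only on $b$, $\ell$ and $p$, unless the
context fixes other data. We set
$\Dd=C_0^\infty(\mathring I\setminus\{y_j\}_j)$ and let $\Dd_*$ be the space of
finite sums $\sum e^{ikx}f_k(y)$ with $f_k\in\Dd$. It is dense in $L^p(M)$ for
$p<\infty$.

In \S2 we collect facts on Rayleigh's equation and on multipliers. In \S3 we
estimate its Green function uniformly in $k$ and $c$. The compactness and
blow-up scheme used there is that of \cite{WZZ2}; the length scale $\rho$ and
the use of the positive inverse square potential come from \cite{IIJ}; the
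weights enter in the manner of Agmon \cite{Ag}. Theorem \ref{T1} is proved in
\S4. There we reduce a stationary formula, by Minkowski's inequality, to
Fourier multipliers, a fixed singular integral and a homogeneous kernel. This
technique belongs to the $L^p$-theory of Schr\"odinger wave operators; see
\cite{Ya} and \cite{GY}. Theorems \ref{T2} and \ref{T3} are proved in \S5 and
\S6. Two lemmas on ordinary differential equations and the examples are
treated in the Appendix.

\section{Preliminaries}

\subsection{The Rayleigh operator and the resolvent}

\begin{lemma}\label{conv}
Let $J$ be a compact interval or a circle. Suppose that $P_n\to P$ in
$C^2(J,\R)$, $q_n\to q$ in $C^1(J)$ and $\gamma_n\to\gamma$ in $\Cp$, and that
$P'\ne0$ wherever $P=\gamma$. Then $q_n/(P_n-\gamma_n)\to q/(P-\gamma)$ in
$H^{-1}(J)=H^1_0(J)^*$.
\end{lemma}

\begin{proof}
Away from the roots of $P=\gamma$ the convergence is uniform. Near a root,
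$(P_n-\gamma_n)^{-1}=(\log(P_n-\gamma_n))'/P_n'$, with the argument taken in
$[-\pi,0]$. The logarithms converge almost everywhere and are bounded in
$L^4$, so they converge in $L^2$.
\end{proof}

Let $\Lambda$ be $\Cp$ with the critical values $b(y_j)$ removed, and let
\[
V_c=\frac{b''}{b-c},\qquad A_{k,c}=-\pa_y^2+k^2+V_c,\quad c\in\Lambda .
\]
Since $H^1_0(I)$ is an algebra, Lemma \ref{conv} shows that
$A_{k,c}\colon H^1_0\to H^{-1}$ is norm continuous in $c\in\Lambda$. It is
symmetric for the bilinear pairing. For $\im c>0$ we have
\[
R_k-c=(b-c)(1+V_cG_k),\qquad R_k^*-c=(1+G_kV_c)(b-c).
\]
If $A_{k,c}$ is invertible, it follows that, in $L^2(I)$ and in $C(I)$,
\begin{align}
(R_k-c)^{-1}f&=\frac{F(\cdot,c)}{b-c},&
F(\cdot,c)&=f-b''A_{k,c}^{-1}\frac f{b-c},\label{res}\\
(R_k^*-c)^{-1}g&=\frac{F_*(\cdot,c)}{b-c},&
F_*(\cdot,c)&=g-A_{k,c}^{-1}\frac{b''g}{b-c}.\label{res*}
\end{align}

\subsection{Homogeneous equations}
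Lemmas \ref{decay} and \ref{model} are proved in the Appendix.

\begin{lemma}\label{decay}
Let $m\ge2$ and $\psi''=Q\psi$ with $Q$ continuous.
\begin{enumerate}
\item Suppose that the equation holds on $(0,s_0]$, that $s^2Q\to m(m-1)$ as
$s\to0$ and that $\int s^{2m-4}|\psi|^2ds<\infty$. Then $\psi=O(s^{m-\ep})$ for
every $\ep>0$, and $\psi'\to0$ as $s\to0$.
\item Suppose that it holds on $[s_0,\infty)$, that
$\liminf_{s\to\infty}s^2\re Q\ge m(m-1)$ and that
$\int s^{-2m}|\psi|^2ds<\infty$. Then $\psi=O(s^{-1/2})$.
\end{enumerate}
\end{lemma}

For real $c$ we have, away from $b^{-1}(c)$, the classical identity
(cf.\ \cite{Ho})
\begin{equation}\label{fact}
|\psi'|^2+V_c|\psi|^2=\Big|\psi'-\frac{b'\psi}{b-c}\Big|^2
+\Big(\frac{b'|\psi|^2}{b-c}\Big)'.
\end{equation}

\begin{lemma}\label{howard}
Let $c\in\R$ and $k\ge1$. If $\psi\in H^1_0(I)$ vanishes on $b^{-1}(c)$ and
solves \eqref{Ray} in $\mathring I\setminus b^{-1}(c)$, then $\psi=0$.
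\end{lemma}

\begin{proof}
On a component $J$ of $\mathring I\setminus b^{-1}(c)$ we have
$\psi\in H^1_0(J)$, and $|b'/(b-c)|^2+|V_c|$ is at most of the order of the
inverse square of the distance to $\pa J$. By Hardy's inequality and density we
may test \eqref{Ray} with $\bar\psi$ and integrate \eqref{fact} without
boundary terms. We obtain $k^2\int_J|\psi|^2\le0$.
\end{proof}

The next lemma concerns the equation obtained by magnifying a critical point.

\begin{lemma}\label{model}
Let $P(s)=\beta s^m$ with $\beta\in\R\setminus\{0\}$ and $m\ge2$. Let $\Sigma$
be $\R$ or a half line with end point $0$, let $\kappa\ge0$ and
$\gamma\in\Cp\setminus\{0\}$. Suppose that $\psi\in H^1_{\rm loc}(\Sigma)$
vanishes on $\pa\Sigma$, that $\int(1+|s|)^{-2m}|\psi|^2ds<\infty$, and that
\[
-\psi''+\kappa^2\psi+\frac{P''}{P-\gamma}\psi=f .
\]
\begin{enumerate}
\item If $f=0$, then $\psi=0$.
\item If $1\in\Sigma$, $\gamma=P(1)$ and $f=\delta_1$, then
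$\beta\im\psi(1)<0$.
\end{enumerate}
\end{lemma}

\subsection{Multipliers and integral operators}
For a sequence $a=(a_k)_{k\ge1}$ we set
\[
a(D)\sum_{k\in\Z}f_ke^{ikx}=\sum_{k\ge1}a_kf_ke^{ikx},\qquad
\|a\|_\Mm=\sup_{k\ge1}\big(|a_k|+k|a_{k+1}-a_k|\big).
\]
We write $\Pi$ for $a(D)$ when $a_k\equiv1$. We use the following classical
results, in which $1<p<\infty$; see \cite{Zy} and \cite[Theorem 319]{HLP}.
\begin{itemize}
\item[(a)] (Marcinkiewicz) $\|a(D)\|_{\Bb(L^p(\T))}\le C_p\|a\|_\Mm$.
\item[(b)] (M.~Riesz) $C_\pm f(r)=\int f(s)(s-r\mp i0)^{-1}ds$ is bounded in
$L^p(\R)$.
\item[(c)] (Privalov) The Cauchy integral maps functions in $C^\theta(\R)$,
$0<\theta<1$, with support in a fixed interval boundedly into $C^\theta(\Cp)$.
\item[(d)] A kernel $H(r,s)\ge0$, homogeneous of degree $-1$, is bounded in
$L^p(0,\infty)$ if $\int_0^\infty H(1,s)s^{-1/p}ds<\infty$.
\item[(e)] The sums $\sum_{k=1}^nk^{-1}\sin kx$ are bounded uniformly in $n$
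and $x$.
\end{itemize}
If $\lambda\ge1$ and $a_k=0$ for $k\notin[\lambda/2,2\lambda]$, then
$f=\sum a_ke^{ikx}$ satisfies
\begin{equation}\label{bern}
\|f\|_{L^1(\T)}\ls\lambda^{-\frac12}\|f\|_2
+\lambda^{\frac12}\|(1-e^{ix})f\|_2\ls\|a\|_\Mm
\end{equation}
by the Schwarz inequality on $|x|<1/\lambda$ and on its complement.

\section{Threshold estimates of the Green function}

\subsection{Scales and weights}
Fix $\rho_0>0$ so small that the sets
$U_j=\{y\in I\colon|y-y_j|\le\rho_0\}$ are disjoint and that, on $U_j$,
$|b^{(n)}|\asymp|y-y_j|^{m_j-n}$ for $n=1,2$. For $c\in\Lambda$ let
\[
r_j(c)=|c-b(y_j)|^{1/m_j},\qquad d(c)=\min\{1,\ \min_j|c-b(y_j)|\},
\]
with $d(c)=1$ if there is no critical point. On $U_j$ we define
\begin{gather*}
\rho(y)=\min\{\rho_0,\ |y-y_j|+r_j(c)\},\\
\sigma=(\rho/\rho_0)^{m_j-1},\qquad
w=(\rho/\rho_0)^{\epsilon_j(m_j-\frac32)},
\end{gather*}
and elsewhere $\rho=\rho_0$ and $\sigma=w=1$. Here the
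$\epsilon_j\in\{-1,0,1\}$ are arbitrary, and we call any such $w$ a
\emph{weight}. These functions depend on $c$. The function $\rho$ is
$1$-Lipschitz, and
\begin{equation}\label{sizes}
|b^{(n)}|\ls\sigma\rho^{1-n}\ \ (n=1,2,3),\qquad
\sigma/\rho\ls1,\qquad\sigma\rho\gtrsim d(c).
\end{equation}
We equip $H^1_0(I)$ with the norm
\[
\|u\|_{k,c}^2=\int_I|u'|^2+(k^2+\rho^{-2})|u|^2
\]
and $H^{-1}(I)$ with the dual norm $\|\cdot\|_{k,c}^*$. Sobolev's inequality on
an interval of length comparable to $\min\{\rho(y),1/k\}$ gives
\begin{equation}\label{sob}
|u(y)|\ls\min\{\rho(y),1/k\}^{\frac12}\|u\|_{k,c}.
\end{equation}

\begin{lemma}\label{ints}
Let $\eta=\im c\in(0,1/2]$ and $u,v\in H^1_0(I)$. Then
\begin{gather}
\int_I\frac{\sigma\,dy}{|b-c|}\ls\log\frac1\eta,\qquad
\int_I\frac{\sigma\,dy}{|b-c|^2}\ls\frac1\eta,\label{int1}\\
\Big|\int_I\frac{b''uv}{(b-c)^2}dy\Big|
\ls(\eta\,d(c))^{-\frac12}\|u\|_{k,c}\|v\|_{k,c}.\label{int2}
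\end{gather}
\end{lemma}

\begin{proof}
Let $\tilde r_j=\theta\min\{r_j(c),\rho_0\}$ with a small fixed $\theta>0$.
Take a cut-off $\chi$ which vanishes for $|y-y_j|\le\tilde r_j$, equals $1$
outside the intervals $|y-y_j|\le2\tilde r_j$, and satisfies $|\chi'|\ls1/\rho$.

The $j$-th interval has length $\ls\rho$, and on it
$|b-c|\ge r_j(c)^{m_j}/2\gtrsim\sigma\rho$. On the support of $\chi$ we have
$|b'|\asymp\sigma$, and we may take $b$ as the variable on each of finitely
many pieces. This proves \eqref{int1}.

Where $\chi\ne1$ we have $|b''||b-c|^{-2}\ls\rho^{-2}/d(c)$, and
$d(c)\ge\eta$. So the part of \eqref{int2} with the factor $1-\chi$ obeys the
stated bound. The other part equals $\int(\chi b''uv/b')'(b-c)^{-1}dy$. By
\eqref{sizes}, \eqref{sob} and the Schwarz inequality it is bounded by a
constant times
\[
\|u\|_{k,c}\|v\|_{k,c}
\Big(\int_{\operatorname{supp}\chi}\frac{dy}{\rho|b-c|^2}\Big)^{\frac12}.
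\]
Since $1/\rho\ls\sigma/d(c)$, \eqref{int2} follows from \eqref{int1}.
\end{proof}

\subsection{Limiting absorption with weights}

\begin{proposition}\label{lap}
Let $b$ be regular. Then $A_{k,c}$ is invertible for all $k\ge1$ and
$c\in\Lambda$ and, for every weight $w$,
\[
\|wA_{k,c}^{-1}f\|_{k,c}\ls\|wf\|_{k,c}^* .
\]
\end{proposition}

\begin{proof}
It suffices to prove $\|u\|_{k,c}\ls\|wA_{k,c}w^{-1}u\|_{k,c}^*$. Indeed,
$A_{k,c}$ is invertible for large $|c|$ and $\Lambda$ is path connected, so
invertibility then follows by the method of continuity.

Suppose that the estimate fails. Then there are $k_n$, $c_n$, weights $w_n$
with fixed $\epsilon_j$, and functions $u_n$ such that
\[
\|u_n\|_{k_n,c_n}=1,\qquad
\|w_nA_{k_n,c_n}w_n^{-1}u_n\|^*_{k_n,c_n}\to0 .
\]
We write $\rho_n$, $V_n$ for the functions associated with $c_n$, and pass to
subsequences freely. Pairing with $\bar u_n$ and taking the real part, we get
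\begin{equation}\label{en}
\int|u_n'|^2+\big(k_n^2-|w_n'/w_n|^2\big)|u_n|^2+\re\int V_n|u_n|^2\to0 .
\end{equation}
If $|c_n|\to\infty$, then $w_n=1$ and $\rho_n=\rho_0$ for large $n$, and
$V_n\to0$ uniformly, which contradicts \eqref{en}. So we may assume that
$c_n\to c\in\Cp$.

\smallskip\noindent\textbf{Step 1.} \emph{$u_n\to0$ uniformly on $I$.}
Let $u_n\to u$ weakly in $H^1_0$ and uniformly. If $k_n\to\infty$, then $u=0$.
Otherwise we may take $k_n=k$. On compact subsets of $I\setminus\Zz_c$ the
$w_n$ are uniformly Lipschitz and converge to a positive function $w$. We test
with $\varphi/w_n$, where $\varphi\in C_0^\infty(\mathring I\setminus\Zz_c)$,
and use Lemma \ref{conv}. It follows that $\psi=u/w$ solves \eqref{Ray} in
$\mathring I\setminus\Zz_c$.

Near $y_j\in\Zz_c$ we have $|\psi|\ls|y-y_j|^{3/2-m_j}|u|$, and $u/|y-y_j|$ is
in $L^2$ by Fatou's lemma. Hence Lemma \ref{decay}\,(1) applies on each side of
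$y_j$, and $\psi\in H^1_0(I)$. Since $b$ is regular, $\psi=0$.

\smallskip\noindent\textbf{Step 2.} \emph{Let $y_j\in\Zz_c$ and
$r_n=r_j(c_n)$. Then $\tilde u_n(s)=r_n^{-1/2}u_n(y_j+r_ns)$ tends to $0$
locally uniformly.} Here $r_n\to0$, and $s$ ranges over a half line if $y_j$ is
on a wall. On every bounded interval, for large $n$,
\[
\int|\tilde u_n'|^2+\big(k_n^2r_n^2+(1+|s|)^{-2}\big)|\tilde u_n|^2\,ds\le1 .
\]
Let $\tilde u$ be the limit of $\tilde u_n$. It vanishes if $k_nr_n\to\infty$.
Otherwise, with $m=m_j$, we may assume that $k_nr_n\to\kappa$ and
$(c_n-c)/r_n^m\to\gamma$, where $|\gamma|=1$. Moreover
$(b(y_j+r_ns)-c)/r_n^m\to\beta_js^m$ with all derivatives, and $w_n$ is a
constant multiple of $\tilde w=(1+|s|)^{\epsilon_j(m-3/2)}$. As in Step 1,
$\psi=\tilde u/\tilde w$ solves the equation of Lemma \ref{model} with $f=0$,
and
\[
\int(1+|s|)^{-2m}|\psi|^2ds\le\int(1+|s|)^{-3}|\tilde u|^2ds<\infty .
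\]
Hence $\tilde u=0$.

\smallskip\noindent\textbf{Step 3.} Let $X_n$ be the union over $y_j\in\Zz_c$
of the sets $\{Kr_j(c_n)\le|y-y_j|\le1/K\}$. If $K$ is large, then on these sets
$(y-y_j)^2V_n$ is as close to $m_j(m_j-1)$ as we wish, while
$|y-y_j||w_n'/w_n|\le m_j-3/2$. Since
\[
m(m-1)-(m-3/2)^2=2m-9/4>1,
\]
we can fix $K$ so that
\begin{equation}\label{pos}
\re V_n-|w_n'/w_n|^2\ge\rho_n^{-2}\quad\text{on }X_n .
\end{equation}
Choose $0\le\chi_n\le1$, equal to $1$ outside $X_n$, as the sum of a fixed
smooth function supported in $I\setminus\Zz_c$ and of functions
$\chi((y-y_j)/r_j(c_n))$ with a fixed $\chi\in C_0^\infty(\R)$. By Steps 1 and
2, the product of each of these cut-offs with $|u_n|^2$, respectively
$|\tilde u_n|^2$, tends to zero in $H^1_0$. The corresponding potentials are
bounded in $H^{-1}$ by Lemma \ref{conv}. Therefore
\[
\int\chi_nV_n|u_n|^2\to0,\qquad
\int\chi_n\big(\rho_n^{-2}+|w_n'/w_n|^2\big)|u_n|^2\to0 .
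\]
Together with \eqref{pos}, this shows that the left side of \eqref{en} is at
least $\|u_n\|_{k_n,c_n}^2-o(1)=1-o(1)$, a contradiction.
\end{proof}

\subsection{Pointwise estimates}
Let $b$ be regular and $\Gamma_k(y,z;c)=(A_{k,c}^{-1}\delta_y)(z)$. This
function is symmetric in $y,z$, continuous on $I\times I\times\Lambda$ and
holomorphic for $\im c>0$. We write $\Gamma$ for the sequence
$(\Gamma_k)_{k\ge1}$ and omit $c$ when it is fixed. Let
\[
E(y,z)=\rho(y)^{\frac12}\rho(z)^{\frac12}\min_w\frac{w(y)}{w(z)},
\]
the minimum being taken over all weights. Since $1/w$ is a weight along with
$w$, the function $E$ is symmetric.

\begin{lemma}\label{green}
The following estimates hold uniformly in $c\in\Lambda$.
\begin{enumerate}
\item $\|\Gamma_k(y,\cdot)\|_{k,c}\ls\rho(y)^{1/2}$, and
\begin{equation}\label{g1}
\|\Gamma(y,z)\|_\Mm\ls E(y,z),\qquad
\|(k\Gamma_k(y,z))_{k\ge1}\|_\Mm\ls1 .
\end{equation}
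\item If $|z-z'|\le\rho(z)/2$, then
\[
\|\Gamma(y,z)-\Gamma(y,z')\|_\Mm\ls E(y,z)\big(|z-z'|/\rho(z)\big)^{\frac12}.
\]
\item If $\eta=\im c\in(0,1/2]$, then \eqref{g1} holds with
$(\eta\,d(c))^{1/2}\pa_c\Gamma$ in place of $\Gamma$.
\item We have
\[
\Big(\frac{\sigma(y)}{\rho(y)}+\frac{\sigma(z)}{\rho(z)}\Big)E(y,z)
\ls\min\{\sigma(y),\sigma(z)\}.
\]
Unless $y$ and $z$ lie in the same $U_j$, the right side may be replaced by
$\sigma(y)\sigma(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The norms for $k$ and $k+1$ are uniformly equivalent,
$\|u\|_{k,c}^*\le k^{-2}\|u\|_{k,c}$, and
\[
A_{k+1,c}^{-1}-A_{k,c}^{-1}=-(2k+1)A_{k+1,c}^{-1}A_{k,c}^{-1}.
\]
So the estimate of Proposition \ref{lap} holds for
$k(A_{k+1,c}^{-1}-A_{k,c}^{-1})$ as well. Next,
$\pa_cA_{k,c}^{-1}=-A_{k,c}^{-1}b''(b-c)^{-2}A_{k,c}^{-1}$. By \eqref{int2} the
estimate holds also for $(\eta\,d(c))^{1/2}\pa_cA_{k,c}^{-1}$ and for $k$ times
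its difference in $k$. If $X$ is any of these four operators, \eqref{sob} gives
\[
\|wX\delta_y\|_{k,c}\ls w(y)\min\{\rho(y),1/k\}^{\frac12}.
\]
A second use of \eqref{sob} yields (1) and (3). For (2) we note that
$\|w\,(X\delta_y)'\|_2$ obeys the same bound, because $|w'|\ls w/\rho$, and
that $w\asymp w(z)$ between $z$ and $z'$.

We prove (4). If $y$ and $z$ do not lie in the same $U_j$, we take
$\epsilon_i=1$ if $y\in U_i$ and $\epsilon_j=-1$ if $z\in U_j$. This gives
$E\ls\sigma(y)\sigma(z)$, and $\sigma/\rho\ls1$. If $y,z\in U_j$ and $m=m_j$,
the choices $\epsilon_j=\mp1$ give
\[
E\ls\rho(y)^{2-m}\rho(z)^{m-1},\qquad E\ls\rho(y)^{m-1}\rho(z)^{2-m}.
\]
Hence $E\ls\min\{\rho(y),\rho(z)\}$ as well, and (4) follows since
$\sigma/\rho\asymp\rho^{m-2}$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

\subsection{Stationary representation formula}
For $f\in\Dd$ and $b(y)\in\Lambda$ we define
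\[
T_kf(y)=\int_I\frac{\Gamma_k(y,z;b(y))f(z)}{b(z)-b(y)-i0}\,dz,
\]
and on $\Dd_*$ we set $T\sum e^{ikx}f_k=\sum_{k\ge1}e^{ikx}T_kf_k$.

\begin{lemma}\label{stat}
For $f,g\in\Dd_*$ and $t\in\R$,
\begin{equation}\label{rep}
\la e^{-tL}\Pi f,g\ra=\la e^{-tL_0}(\Pi-b''T)f,\ (\Pi-Tb'')g\ra .
\end{equation}
\end{lemma}

\begin{proof}
It is enough to treat a single $k\ge1$ and $f,g\in\Dd$. By \eqref{res} and
complex conjugation, the spectrum of $R=R_k$ is real. For $\tau\in\R$, $\eta>0$
and $c=s+i\eta$, the holomorphic functional calculus gives
\[
e^{-\eta|\tau|}e^{-i\tau R}
=\frac\eta\pi\int_\R e^{-i\tau s}(R-\bar c)^{-1}(R-c)^{-1}ds,
\]
because the scalar identity holds in a strip around the real axis. Thus, by
\eqref{res} and \eqref{res*},
\[
e^{-\eta|\tau|}\la e^{-i\tau R}f,g\ra=\int_I\int_\R
\frac{\eta\,e^{-i\tau s}F(y,c)\overline{F_*(y,c)}}
{\pi\big((b(y)-s)^2+\eta^2\big)}\,ds\,dy .
\]
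By Lemma \ref{conv}, $f/(b-c)$ and $b''g/(b-c)$ are bounded and continuous
$H^{-1}$-valued functions of $c\in\Cp$. By Proposition \ref{lap}, $F$ and $F_*$
are therefore bounded and continuous on $I\times\Lambda$. As $\eta\to0$ the
right side converges to
$\int e^{-i\tau b(y)}F(y,b(y))\overline{F_*(y,b(y))}\,dy$. Here
$F(y,b(y))=(f-b''T_kf)(y)$ and $F_*(y,b(y))=(g-T_kb''g)(y)$. Take $\tau=kt$.
\end{proof}

\subsection{Boundedness of the two factors}

\begin{proposition}\label{Lp}
The operators $b''T$ and $Tb''$ are bounded in $L^p(M)$ for $1<p<\infty$.
\end{proposition}

\begin{proof}
We cut $I$ at the points $y_j$ and at the end points of the $U_j$ into finitely
many intervals $J$. It suffices to estimate
\[
Sf(\cdot,y)=\int_J
\frac{\alpha(y,z)\,\Gamma(y,z;c)(D)f(\cdot,z)}{b(z)-c-i0}\,dz,\qquad c=b(y),
\]
where $\alpha(y,z)$ is $b''(y)$ or $b''(z)$. We discard the finitely many $y$
for which $c$ is the value of $b$ at an end point of some $J$.

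\smallskip\noindent\textbf{Step 1. The symbol.}
If $J\subset U_j$, let $e=y_j$ and $m=m_j$. Otherwise let $e$ be an end point
of $J$ and $m=1$. Then $s=|b(z)-b(e)|^{1/m}$ is a smooth coordinate on $J$ with
range $[0,s_J]$, and $b(z)=b(e)+\iota s^m$ with $\iota=\pm1$. Let
\[
r=r(y)=|c-b(e)|^{1/m}.
\]
Since $c$ stays bounded, we have $\sigma(z)\asymp(s+r)^{m-1}$ and
$\rho(z)\gtrsim s+r$ on $J$. Also $\sigma(y)\asymp|b'(y)|$, because $c=b(y)$.
Put $\vartheta(y)=1$ if $y$ and $J$ lie in the same $U_j$, and
$\vartheta(y)=|b'(y)|$ otherwise. By \eqref{sizes} and Lemma \ref{green}\,(1),
(2), (4), the sequence $g(s)=\alpha(y,z)\Gamma(y,z;c)|dz/ds|$ satisfies
\begin{align*}
\|g(s)\|_\Mm&\ls\vartheta(y)(s+r)^{m-1},\\
\|g(s)-g(s')\|_\Mm&\ls\vartheta(y)(s+r)^{m-\frac32}|s-s'|^{\frac12},
\end{align*}
the latter when $|s-s'|/(s+r)$ is below a small constant.

\smallskip\noindent\textbf{Step 2. Reduction to a model operator.}
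Regard $f$ as a function of $(x,s)$, extended by zero outside $[0,s_J]$, and
let
\[
Nf(r)=\sum_\pm\|C_\pm f(\cdot,r)\|_{L^p(\T)}
+\int_0^{s_J}\frac{\|f(\cdot,s)\|_{L^p(\T)}}
{|s-r|^{\frac12}(s+r)^{\frac12}}\,ds,
\]
where $C_\pm$ acts in $s$. By (b), Fubini's theorem and (d),
\begin{equation}\label{N}
\|Nf\|_{L^p(0,\infty)}\ls\|f\|_{L^p(M)}.
\end{equation}
We claim that
\begin{equation}\label{claim}
\|Sf(\cdot,y)\|_{L^p(\T)}\ls\vartheta(y)\,Nf(r(y)).
\end{equation}
If $\iota(c-b(e))<0$, then $|b(z)-c|\asymp(s+r)^m$, and \eqref{claim} follows
from (a) and Minkowski's inequality.

If $\iota(c-b(e))>0$, then $b(z)-c=\iota(s-r)q(s)$, where
$q(s)=\sum_{i=0}^{m-1}s^ir^{m-1-i}\asymp(s+r)^{m-1}$ and $|q'|\ls q/(s+r)$. By
Step 1, $h=\iota g/q$ satisfies, now for all $s,s'\in[0,s_J]$,
\[
\|h(s)\|_\Mm\ls\vartheta(y),\qquad
\|h(s)-h(s')\|_\Mm\ls\vartheta(y)\Big(\frac{|s-s'|}{s+r}\Big)^{\frac12}.
\]
Let $s_*=\min\{r,s_J\}$, so that $|s-s_*|\le|s-r|$ on $[0,s_J]$. Then
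\[
Sf(\cdot,y)=h(s_*)(D)\,C_\iota f(\cdot,r)
+\int_0^{s_J}\frac{(h(s)-h(s_*))(D)f(\cdot,s)}{s-r}\,ds .
\]
Again (a) and Minkowski's inequality give \eqref{claim}.

\smallskip\noindent\textbf{Step 3. Integration in $y$.}
If $J\subset U_j$, then $y\mapsto r(y)$ is bi-Lipschitz on each side of $y_j$
in $U_j$. So the integral of $Nf(r(y))^p$ over $U_j$ is $\ls\|Nf\|_p^p$. For
all other $y$ we have $\vartheta(y)^p\ls|b'(y)|$. We take $c=b(y)$ as the
variable on each interval of monotonicity and note that $|dc|=mr^{m-1}dr$ with
$r$ bounded. Hence
\[
\int_I|b'(y)|\,Nf(r(y))^p\,dy\ls\|Nf\|_p^p .
\]
The proposition now follows from \eqref{N} and \eqref{claim}.
\end{proof}

\subsection{Completion of the proof}
We apply Proposition \ref{Lp} with the exponents $p$ and $p'=p/(p-1)$ to
\eqref{rep}. It follows that
\begin{equation}\label{rep2}
e^{-tL}\Pi=(\Pi-Tb'')^*\,e^{-tL_0}\,(\Pi-b''T)
\end{equation}
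is bounded in $L^p(M)$ uniformly in $t$. The negative wave numbers are obtained
by complex conjugation, and $e^{-tL}$ fixes functions of $y$ alone. Thus
$e^{-tL}$ is uniformly bounded.

For $f\in\Dd$ and $k\ne0$, two integrations by parts give
$\|G_ke^{-iktb}f\|_\infty=O(t^{-2})$, since the second derivative of the kernel
of $G_k$ is a finite measure. Hence, for $h\in\Dd_*$, the derivative
$e^{tL}Be^{-tL_0}h$ of $e^{tL}e^{-tL_0}h$ is integrable in $t$. By density the
strong limits $W_\pm$ exist. They preserve each wave number and satisfy
$e^{-tL}W_\pm=W_\pm e^{-tL_0}$. They are bounded below, because
$\|h\|_p\ls\|e^{tL}e^{-tL_0}h\|_p$.

It remains to show that they are onto. Let $W_{+,k}$ be the action of $W_+$ on
the wave number $k\ge1$, and let $h,g\in\Dd$. The spectrum of $R_k^*$ in $C(I)$
is real by \eqref{res*}, so
$\int_0^\infty e^{i\tau c}e^{-i\tau R_k^*}d\tau=-i(R_k^*-c)^{-1}$ in
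$\Bb(C(I))$ for $\im c>0$. Using this at the point $y$ with $c=b(y)+i\eta$, we
obtain
\begin{align*}
\la W_{+,k}h,g\ra&=\lim_{\eta\to0}\eta\int_0^\infty e^{-\eta\tau}
\la e^{-i\tau b}h,e^{-i\tau R_k^*}g\ra\,d\tau\\
&=\lim_{\eta\to0}\int_Ih(y)\overline{F_*(y,b(y)+i\eta)}\,dy
=\la h,g-T_kb''g\ra .
\end{align*}
So $W_+\Pi=(\Pi-Tb'')^*$, and \eqref{rep2} at $t=0$ shows that the range of
$W_+$ contains that of $\Pi$. Since $W_+$ commutes with complex conjugation and
fixes functions of $y$ alone, it is onto. The reflection $x\to-x$ gives the
same for $W_-$. This proves Theorem \ref{T1}.\qed

\begin{proof}[Proof of Corollary \ref{Cor}]
The two-sided bound follows from \eqref{inter}. With $h=W_\pm^{-1}\omega_0$ we
have
\[
\|\omega(t)-e^{-tL_0}h\|_p\ls\|W_\pm h-e^{tL}e^{-tL_0}h\|_p\to0 .
\]
If $\int\omega_0\,dx=0$, then $\int h\,dx=0$, and $e^{-tL_0}h\to0$ weakly by
the Riemann--Lebesgue lemma and density. Finally, $\nabla^\perp\Delta^{-1}$ is
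compact from $L^p$ to $L^p$, and to $C(M)$ if $p>2$.
\end{proof}

\section{Proof of Theorem \ref{T2}}

Let $\psi$ be a mode. If $\im c>0$, then $k^2\psi-\psi''$ is an eigenfunction
of $R_k$ with eigenvalue $c$, and the growth is exponential. So let $c$ be
real. Let $\mathcal S$ be the finite set of points of $\mathring I$ at which
$b=c$ and $b'\ne0$, and let $\xi=\psi/(b-c)$ away from $\mathcal S$. The local
behavior of $\psi$ is as follows.
\begin{itemize}
\item At a point of $\Zz_c$, Lemma \ref{decay}\,(1) shows that $\psi$ and
$\psi'$ vanish and that $\xi\in L^q$ nearby for all $q<\infty$. In particular
\eqref{Ray} holds in all of $\mathring I$.
\item Near a wall at which $b=c$ and $b'\ne0$, Hardy's inequality gives
$\xi\in L^2$. Hence $\psi\in H^2$ and $\xi$ is bounded there.
\item Near $y_*\in\mathcal S$ we have
$\psi''=\psi(y_*)V_c+O(|y-y_*|^{-1/2})$. Hence $\psi'$ has at most a
logarithmic singularity, and $\psi\in C^{1-\ep}$ for every $\ep\in(0,1)$.
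\end{itemize}
By Lemma \ref{howard}, $\psi(y_*)\ne0$ for some $y_*\in\mathcal S$.

Let $\chi$ be a smooth cut-off which equals $1$ near $\mathcal S$ and is
supported in small intervals around its points. For small $\eta>0$ we set
\[
\phi_\eta=\frac{\chi\psi}{b-c-i\eta}+(1-\chi)\xi .
\]
Then $\phi_\eta\in L^{p'}(I)$ and $\|\phi_\eta\|_{p'}\gtrsim\eta^{-1/p}$. Since
$\psi=-G_k(V_c\psi)$,
\[
(R_k^*-c-i\eta)\phi_\eta=-i\eta(1-\chi)\xi
+G_k\Big(\frac{b''\chi\psi}{b-c-i\eta}-\frac{b''\chi\psi}{b-c-i0}\Big).
\]
The kernel of $G_k$ is Lipschitz, so by (c) the last term is $O(\eta^{1-\ep})$
uniformly on $I$.

Suppose that $\|e^{-tL}\|_{\Bb(L^p)}\ls(1+t)^\alpha$ for $t\ge0$, with
$\alpha\ge0$. By duality and complex conjugation, $e^{-i\tau R_k^*}$ obeys the
same bound in $L^{p'}(I)$ for $\tau\ge0$. Its Laplace transform gives
$\|(R_k^*-c-i\eta)^{-1}\|_{\Bb(L^{p'})}\ls\eta^{-1-\alpha}$. Therefore
$\eta^{-1/p}\ls\eta^{-\alpha-\ep}$ for every $\ep>0$, and $\alpha\ge1/p$.\qed

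\section{Proof of Theorem \ref{T3}}

We may assume that $t\ge2$. By \eqref{res} and Laplace inversion,
$e^{-iktR_k}-e^{-iktb}$ has the kernel $b''(y)K_k(y,z)$, where, for any
$\eta>0$,
\begin{equation}\label{Kk}
K_k(y,z)=-\frac1{2\pi i}\int_{\im c=\eta}
\frac{e^{-iktc}\,\Gamma_k(y,z;c)}{(b(y)-c)(b(z)-c)}\,dc .
\end{equation}
Accordingly, $e^{-tL}-e^{-tL_0}$ has the kernel
$(2\pi)^{-1}b''(y)K(x-x',y,z)$ with $K=2\re\sum_{k\ge1}K_ke^{ikx}$; the
convergence of the series is part of \S\ref{up}. The function
$\Kk(y,z)=\|K(\cdot,y,z)\|_{L^1(\T)}$ is symmetric. Up to the factor
$(2\pi)^{-1}$, the norms of $e^{-tL}-e^{-tL_0}$ in $L^\infty$ and in $L^1$ are
respectively
\begin{equation}\label{norms}
\esssup_y\int_I|b''(y)|\Kk(y,z)\,dz,\qquad
\esssup_y\int_I|b''(z)|\Kk(y,z)\,dz .
\end{equation}
Since $\|e^{-tL_0}\|=1\le\|e^{-tL}\|$, it suffices to bound \eqref{norms} from
above for $t\ge2$ and from below for large $t$.

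\subsection{Upper bound}\label{up}
Let $\sum_\lambda\varphi(k/\lambda)=1$, $\lambda=1,2,4,\dots$, be a smooth
partition of unity on $k\ge1$ with $\operatorname{supp}\varphi\subset[1/2,2]$.
Let $\Kk_\lambda(y,z)$ be the $L^1(\T)$-norm of
$\sum_k\varphi(k/\lambda)K_ke^{ikx}$. For this block we take
$\eta=1/(\lambda t)$ in \eqref{Kk} and integrate by parts once in $c$. This
produces the factor
\[
(kt)^{-1}e^{-iktc}=\eta\cdot(\lambda/k)e^{k/\lambda}\cdot e^{-ikt\re c}.
\]
The middle factor may be absorbed in $\varphi$, and the last one is a
translation in $x$.

Let $m=\max_jm_j$, and $m=1$ if there is no critical point. On the line
$\im c=\eta$ we have $\sigma\gtrsim\eta^{1-1/m}$, so that
\[
\min\{\sigma,1/\lambda\}\ls\theta_\lambda\sigma,\qquad
\theta_\lambda=\min\{1,\ t^{1-1/m}\lambda^{-1/m}\}.
\]
By \eqref{bern}, \eqref{sizes} and Lemma \ref{green}\,(1), (3), (4), the
quantity $(|b''(y)|+|b''(z)|)\Kk_\lambda(y,z)$ is therefore bounded by a
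constant times
\[
\theta_\lambda\int_{\im c=\eta}\frac{\sigma(z)}{|b(y)-c||b(z)-c|}
\Big(\frac\eta{|b(y)-c|}+\frac\eta{|b(z)-c|}+\sqrt{\frac\eta{d(c)}}\Big)|dc| .
\]
We integrate this in $z$. The part $|c|\ge2+2\|b\|_\infty$ contributes
$O(\theta_\lambda)$. On the remaining segment we use \eqref{int1} together with
\[
\int\frac{\eta\,|dc|}{|b(y)-c|^2}\ls1,\quad
\int\frac{|dc|}{|b(y)-c|}\ls\log\frac1\eta,\quad
\int\frac{\sqrt\eta\,|dc|}{|b(y)-c|\sqrt{d(c)}}\ls1 .
\]
The last estimate is H\"older's inequality with the exponents $3/2$ and $3$.
Each of the three terms thus contributes $O(\theta_\lambda\log(1/\eta))$. So
both quantities in \eqref{norms} are bounded by a constant times
\[
\sum_\lambda\theta_\lambda\log(\lambda t)\ls
\begin{cases}\log t,&m=1,\\(\log t)^2,&m\ge2.\end{cases}
\]

\subsection{Lower bound}
Let $y\in\mathring I$ with $\zeta=b(y)\in\Lambda$, and put $d=d(\zeta)$,
$\zeta'=b(z)$ and $\Gamma_k^0=\Gamma_k(y,y;\zeta)$. For $\im c>0$ we have,
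uniformly in $k$,
\[
|\Gamma_k(y,z;c)-\Gamma_k^0|\ls|y-z|^{\frac12}+d^{-\frac12}|c-\zeta|^{\frac12}.
\]
The first term comes from the $H^1$-bound in Lemma \ref{green}\,(1). For
$|c-\zeta|\le d/4$ the second comes from integrating the bound of Lemma
\ref{green}\,(3) along the path which rises from $\zeta$ to the height
$|c-\zeta|$, moves horizontally and descends to $c$. For other $c$ it comes
from the boundedness of $\Gamma_k$.

We take $\eta=1/(kt)$ in \eqref{Kk} and replace $\Gamma_k$ by $\Gamma_k^0$. The
main term is computed by residues, and the error is estimated by taking
absolute values. For $\zeta'\ne\zeta$ this gives
\begin{equation}\label{asy}
e^{ikt\zeta}K_k(y,z)=\frac{\Gamma_k^0\big(e^{-ikt(\zeta'-\zeta)}-1\big)
+O\big((|y-z|/d)^{\frac12}\log(kt)\big)}{\zeta'-\zeta}.
\end{equation}

Let $Y=[y+t^{-1/2},y+t^{-1/4}]$. In both cases below, $b'$ and $b''$ are
comparable to their values at $y$ throughout $[y,y+t^{-1/4}]$, and
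$|b'(y)|\ge t^{-1/4}$. As $z$ runs over $Y$, $|\zeta'-\zeta|$ runs over an
interval $[u_0,u_1]$ with $tu_0\ge1$ and $\log(u_1/u_0)\asymp\log t$. Since
$\int_{u_0}^{u_1}e^{\pm iktu}du/u=O(1)$, \eqref{asy} implies, for $k\le t$,
\begin{multline}\label{avg}
\int_Ye^{ikt\zeta}K_k(y,z)b'(z)\,dz\\
=-\Gamma_k^0\Big(\log\frac{u_1}{u_0}+O(1)\Big)
+O\big(d^{-\frac12}t^{-\frac18}\log^2t\big).
\end{multline}
To bound both quantities in \eqref{norms} from below, it is enough to bound
$|b''(y)|\int_Y\Kk(y,z)dz$ from below for all $y$ in some interval.

\smallskip\noindent\textbf{The case without critical points.}
Let $y$ vary in a compact interval of $\mathring I$ on which $b''\ne0$. Here
$b^{-1}(\zeta)=\{y\}$. If $\Gamma_1^0$ were zero, Lemma \ref{howard} would give
$\Gamma_1(y,\cdot\,;\zeta)=0$, which is impossible. So $|\Gamma_1^0|\gtrsim1$
by continuity. Since $\Kk\gtrsim|K_1|$, \eqref{avg} with $k=1$ yields the lower
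bound $\log t$.

\smallskip\noindent\textbf{The case of a critical point $y_j$.}
Reflecting $I$ if necessary, we may assume that $y=y_j+r$ lies in
$\mathring I$ for small $r>0$. Then $|\Gamma_k^0|\ls r$ by \eqref{g1}.

\begin{lemma}\label{imag}
If $r$ is small and $1\le k\le r^{-1/2}$, then $-\beta_j\im\Gamma_k^0\gtrsim r$.
\end{lemma}

\begin{proof}
Consider any sequence of such pairs $(r,k)$ with $r\to0$. Let
$P_r(s)=r^{-m_j}(b(y_j+rs)-b(y_j))$. The functions
$\psi_r(s)=r^{-1}\Gamma_k(y,y_j+rs;\zeta)$ solve
\[
-\psi_r''+k^2r^2\psi_r+\frac{P_r''}{P_r-P_r(1)}\psi_r=\delta_1 .
\]
By Lemma \ref{green}\,(1), $\int|\psi_r'|^2+(1+|s|)^{-2}|\psi_r|^2ds$, taken
over $|s|\le\rho_0/r$, is bounded. By Lemma \ref{conv}, a subsequence converges
locally uniformly to a function $\psi$ as in Lemma \ref{model}\,(2), with
$\kappa=0$ and $\beta=\beta_j$. Along it,
$\beta_j\im\Gamma_k^0/r\to\beta_j\im\psi(1)<0$. As the sequence was arbitrary,
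the lemma follows.
\end{proof}

Let $t^{-1/(20m_j)}\le r\le2t^{-1/(20m_j)}$, and let $n$ be the integer part of
$r^{-1/2}$. Then $d\asymp t^{-1/20}$ and $r\ge t^{-1/40}$, so the last term of
\eqref{avg} is $O(t^{-1/10}\log^2t)=o(r)$. Testing $K(x+t\zeta,y,z)$ against
the bounded function in (e), we obtain
\[
\Kk(y,z)\gtrsim\Big|\sum_{k=1}^n\frac1k\im\big(e^{ikt\zeta}K_k(y,z)\big)\Big| .
\]
We multiply this by $|b'(z)|$, integrate over $Y$ and use \eqref{avg}. By Lemma
\ref{imag} all terms of the sum then have the same sign, and
\[
|b'(y)|\int_Y\Kk(y,z)\,dz\gtrsim r\log t\sum_{k=1}^n\frac1k
\gtrsim r(\log t)^2 .
\]
Since $r|b''(y)|\asymp|b'(y)|$, this is the lower bound $(\log t)^2$. Theorem
\ref{T3} is proved.\qed

\section{Appendix}

\subsection{Proof of Lemma \ref{decay}}
Put $s=e^{-\tau}$ in case (1) and $s=e^\tau$ in case (2), and let
$v(\tau)=s^{-1/2}|\psi(s)|$. Fix $\mu\in(m-1,m-1/2)$. We have
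$|\psi|''\ge(\re Q)|\psi|$ in the sense of distributions, and
$m(m-1)+1/4=(m-1/2)^2$. Hence $v''\ge\mu^2v$ for $\tau\ge\tau_0$, if $\tau_0$
is large. By the maximum principle, for $\tau_0\le\tau\le\tau_1$,
\[
v(\tau)\le v(\tau_0)e^{-\mu(\tau-\tau_0)}+v(\tau_1)e^{-\mu(\tau_1-\tau)}.
\]
In both cases the hypothesis says that
$\int^\infty v^2e^{-2(m-1)\tau}d\tau<\infty$. So we may let $\tau_1\to\infty$
along a sequence on which $v(\tau_1)\le e^{(m-1)\tau_1}$, and we get
$v=O(e^{-\mu\tau})$.

This gives both bounds on $\psi$. In case (1), $\psi''=O(s^{m-2-\ep})$ is
integrable. So $\psi'$ has a limit at $0$, which vanishes because
$\psi=o(s)$.\qed

\subsection{Proof of Lemma \ref{model}}
By Lemma \ref{decay}\,(2), $\psi=O(|s|^{-1/2})$ at infinity. There $\psi''$ is
bounded by the equation, hence so is $\psi'$, and $\bar\psi\psi'\to0$. Write
$f=a\delta_1$ with $a=0$ or $a=1$. Testing with $\bar\psi$, we obtain
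\begin{equation}\label{id}
\int|\psi'|^2+\kappa^2|\psi|^2+\int\frac{P''|\psi|^2}{P-\gamma}
=a\overline{\psi(1)} .
\end{equation}

Let $\im\gamma>0$, so that $a=0$. The imaginary part of \eqref{id} gives
$\int P''|\psi|^2|P-\gamma|^{-2}=0$. The real part of the last integral in
\eqref{id} is then $\int PP''|\psi|^2|P-\gamma|^{-2}$, which is non-negative.
So $\psi'=0$, and $\psi=0$.

Let $\gamma$ be real. The imaginary part of \eqref{id} reads
\[
\pi\sum_{P(s)=\gamma}\frac{P''(s)|\psi(s)|^2}{|P'(s)|}=-a\im\psi(1).
\]
At every root, $P''$ has the sign of $\gamma$. It therefore suffices to show
that $\psi=0$ if $\psi$ vanishes at all roots. This proves (1), and it proves
(2) because $\psi=0$ is impossible when $a=1$.

If $\psi$ vanishes at all roots, the right side of \eqref{id} is zero. We use
\eqref{fact} with $P,\gamma$ in place of $b,c$. The boundary terms vanish,
since $|\psi|^2=o(|s-s_0|)$ at a root $s_0$. So $\psi=C_J(P-\gamma)$ on each
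component $J$ of $\Sigma\setminus P^{-1}(\gamma)$. We have $C_J=0$ if $J$ is
unbounded or contains the end point of $\Sigma$. The only other possibility is
$J=(-s_0,s_0)$, with $\Sigma=\R$ and $m$ even. Near $-s_0$ we have
$\psi''\in L^2$ by Hardy's inequality. So $\psi'$ is continuous there, and
again $C_J=0$.\qed

\subsection{Examples of regular profiles}\label{ex}
We recall the classical arguments. If $\psi$ is a mode, we test \eqref{Ray}
with $\bar\psi$; for real $c$ this is justified by the local description in
\S5. The imaginary part gives
\begin{equation}\label{ray}
\int\frac{b''|\psi|^2}{|b-c|^2}=0\ \ (\im c>0),\qquad
\sum_{y\in\mathcal S}\frac{b''(y)|\psi(y)|^2}{|b'(y)|}=0\ \ (c\in\R).
\end{equation}
For real $c$ we saw in \S5 that $\psi$ does not vanish identically on
$\mathcal S$. Hence $b$ is regular if $b''$ does not change sign and vanishes
at most at critical points. This covers $(y-\ell/2)^{2n}$, $n\ge1$.

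Let $b=\sin\mu y$ with $\mu=2\pi/\ell<1$, so that $b''=-\mu^2b$. Real $c\ne0$
is excluded by \eqref{ray}. For $c=0$ the equation is
$-\psi''+(k^2-\mu^2)\psi=0$, which has no non-trivial periodic solution. For
$\im c>0$, the real part and \eqref{ray} give
\[
k^2\int|\psi|^2\le\mu^2\int\frac{b(b-2\re c)}{|b-c|^2}|\psi|^2
\le\mu^2\int|\psi|^2,
\]
so that $\psi=0$. Thus $b$ is regular.

\end{document}
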